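\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{From Large Complex Structure Limits to Toric Degenerations\\
via Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every maximally degenerate algebraic family of polarized
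Calabi-Yau manifolds can be filled in, after a base change, by a reduced
union of toric varieties with trivial dualizing sheaf. There is no
restriction on the dimension or on the way the family is constructed. For an
arbitrary degeneration we find a central fiber on each of whose components a
torus acts with orbits of dimension at least that of the essential skeleton.

It follows that the tropical theta functions of a maximal degeneration form
a finite complex of rational polytopes, whose lattice points index a basis
of sections. This complex compactifies the base of the semi-flat region in
its Legendre dual affine structure. It is also the base of a singular
Lagrangian torus fibration of the Calabi-Yau manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that a Calabi-Yau manifold at a large
complex structure limit can always be broken into toric pieces. The moment
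polytopes of the pieces then give a compact base for the dual torus
fibration.

The transform of Leung, Yau and Zaslow \cite{LYZ} takes place over a real
manifold with two affine structures. These have coordinates $x^j$ and
$\widetilde x_j=\partial\phi/\partial x^j$, where $\phi$ solves the real
Monge-Amp\`ere equation, and each is the complex affine structure of one
member of a mirror pair, as proposed in \cite{SYZ}. The construction is
local, and \cite{LYZ} leaves open the passage to compact manifolds, where
there are singular fibers. By recent work of Li \cite{Li1,Li2} and Blum and
Liu \cite{BL}, every maximal degeneration has a semi-flat region of almost
full volume. In the coordinates $x^j$ its base is compactified by a finite
simplicial complex, the essential skeleton. In the coordinates
$\widetilde x_j$ one has only a space of limits of theta functions. Li hopes
that this space is the skeleton of the mirror \cite{Li2}, but to our
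knowledge it was not known to be a polyhedron.

The program of Gross and Siebert \cite{GS1,GS2} deals with singular fibers
by assuming from the start that the central fiber is a union of toric
varieties. It has been a standing question whether every large complex
structure limit has such a central fiber. This is so for abelian varieties
\cite{Mu,AN} and for the standard families of Batyrev-Borisov complete
intersections \cite{G}, and theta functions give toric degenerations of
cluster varieties \cite{GHKK}. In general the minimal model program gives a
central fiber whose components are log Calabi-Yau pairs \cite{NX}. Such
pairs need not be toric, or even rational \cite{Ka}. Our main result is the
following. The terms are recalled in section 2.

\begin{theorem}\label{main}
Let $(X,L)$ be a polarized family of Calabi-Yau $n$-folds over a punctured
algebraic curve, with essential skeleton of dimension $m$. After a finite
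base change, $X$ has a normal projective model $\cY$, on which a multiple of
$L$ extends to a relatively ample line bundle, with the following
properties.
\begin{enumerate}
\item[(i)] The central fiber $Y$ is reduced, $K_\cY\sim0$, and $(\cY,Y)$ is
log canonical. Thus $Y$ is Gorenstein and semi-log canonical, with trivial
dualizing sheaf.
\item[(ii)] An algebraic torus acts on the polarized scheme $Y$, and on
every irreducible component its general orbit has dimension at least $m$.
\item[(iii)] If the degeneration is maximal, that is if $m=n$, then every
component of $Y$ is a toric variety (possibly non-normal), and the conductor
on its normalization is the whole toric boundary.
\end{enumerate}
\end{theorem}

We start from the basis of sections constructed in \cite{BL}, and from the
degeneration which Blum and Liu attach to a finite set $V$ of points of the
skeleton. A torus acts on its central fiber. What has to be shown is that,
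for some \emph{finite} $V$, it has large orbits on \emph{every} component.
If not, there is an infinite chain of components whose orbits have dimension
less than $m$. We show that such a chain identifies the rational points of
the skeleton, denominators included, with the rational points of a bounded
convex set of dimension less than $m$. Counting points with a given
denominator gives a contradiction.

This is carried out in section 3. In section 4 we deduce that the tropical
theta functions form a finite polyhedron $B$ (Theorem \ref{poly}) whose
affine coordinates are the $\widetilde x_j$ (Theorem \ref{legendre}). In
section 5 we map the Calabi-Yau manifold itself onto $B$ (Theorem
\ref{fibration}).

Theorem \ref{main} describes the central fiber. The definition of a toric
degeneration in \cite{GS1} imposes further local conditions, chiefly that
the total space be toric at the general point of every toric stratum. We do
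not prove these, and we do not construct the mirror family.

\section{Skeleta and Theta Functions}

Let $\cO$ be the local ring of a smooth complex algebraic curve at a point,
with uniformizer $t$ and fraction field $K$. Write $\cO_N=\cO[t^{1/N}]$ and
$K_N=K(t^{1/N})$. All valuations are normalized to take the value $1$ on
$t$. Let $X$ be a smooth, projective, geometrically connected variety over
$K$ of dimension $n\geq1$, with a nowhere vanishing $n$-form $\Omega$ and a
very ample line bundle $L$. After a base change we may fix a semistable
model, that is, a regular projective model whose central fiber is reduced
with simple normal crossings. Multiply $\Omega$ by a power of $t$ so that
the worst pole of
\[
\eta=\Omega\wedge dt/t
\]
along the central fiber is a simple pole.

The \emph{essential skeleton} $S$ \cite{KS,NX} is the subcomplex of the dual
complex spanned by the components along which $\eta$ has a pole. A point
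$x\in S$ is regarded as the monomial valuation on $K(X)$ whose values on
local equations of the components are the barycentric coordinates of $x$.
Put $m=\dim S$. Let $S_k$ be the set of points whose value group lies in
$\frac1k\Z$. These are the points with barycentric coordinates in
$\frac1k\Z$, so for some $c_0>0$
\begin{equation}\label{count}
c_0k^m\leq\#S_k<\infty .
\end{equation}
We write $S_\Q=\bigcup_kS_k$.

We use the following standard facts. The base change of the semistable model
to $\cO_N$ is toroidal and has the same strata. Hence $S$ is unchanged by
base change, and each $x\in S$ extends uniquely to $K_N(X)$. The form $\eta$
has at most a simple pole along any prime divisor on any normal model over
any $\cO_N$, and the divisors along which it has a pole give exactly the
points of $S_\Q$. Finally:
\begin{quote}
(M) If $V\subset S_N$, there is a projective $\Q$-factorial klt model $\cX$
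over $\cO_N$ whose central fiber is reduced, equals $-\operatorname{div}\eta$,
and has the points of $V$ among its components.
\end{quote}
To obtain it, take a minimal dlt model with reduced central fiber \cite{NX}
and extract the missing divisors \cite[Corollary 1.4.3]{BCHM}. They have
multiplicity one because $V\subset S_N$.

Let $R=\bigoplus_{l\geq0}R_l$ with $R_l=H^0(X,L^l)$. Extend $L$ to a line
bundle on the semistable model. Dividing by a local generator, we can
evaluate each $x\in S$ on sections. For $s\in R_l\otimes K_N$ nonzero, the
function $x\mapsto-x(s)$ is convex and piecewise affine on each simplex, and
\begin{equation}\label{lip}
|x(s)-x'(s)|\leq C\,l\operatorname{dist}(x,x'),
\end{equation}
where the distance is taken in the dual complex and $C$ is independent of
$s$ and $l$ (\cite[Theorem 6.1]{BFJ}, see also \cite[Lemma 2.3]{Li1}).

The main outside input is the theorem of Blum and Liu
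\cite[Theorem 1.3]{BL}. After $L$ is replaced by a multiple, each $R_l$ has
a basis $\Theta_l$ such that
\begin{equation}\label{vi}
x\Big(\sum_{\theta\in\Theta_l}a_\theta\theta\Big)
=\min_\theta\big(\val a_\theta+x(\theta)\big)
\qquad\text{for all }x\in S\text{ and }a_\theta\in K.
\end{equation}
They work over $\C(\!(t)\!)$. By (\ref{lip}), property (\ref{vi}) survives a
perturbation of the basis to high order in $t$, so the basis can be taken
over $K$. It also holds for $a_\theta\in K_N$. Indeed the extension of $x$
is Galois invariant, so its value on $\sum_{j=0}^{N-1}t^{j/N}s_j$ is the
minimum of its values on these Galois eigenvectors.

We take $\Theta_0=\{1\}$, put $\Theta=\bigsqcup_l\Theta_l$, and call its
elements \emph{theta functions}. The degree is written as a function $l$ on
$\Theta$. Expand a product of theta functions as
$\theta_1\cdots\theta_p=\sum_\vartheta a_\vartheta\vartheta$. By (\ref{vi}),
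each nonzero term has a nonnegative \emph{excess} at every $x\in S$:
\begin{equation}\label{excess}
e_x(\vartheta)=\val a_\vartheta+x(\vartheta)-x(\theta_1)-\cdots-x(\theta_p)
\geq0 .
\end{equation}

\section{Degeneration to a Union of Toric Varieties}

In this section we prove Theorem \ref{main}. Section 3.1 attaches a central
fiber to a finite set of valuations. Section 3.2 compares the components
obtained from different sets, and section 3.3 contains the counting
argument.

\subsection{Degeneration along finitely many valuations}

Fix $V=\{v_0,\dots,v_r\}\subset S_N$. Let $A_V$ be the complex vector space
with basis $\Theta$. To multiply theta functions in $A_V$, expand their
product in $R$, keep the terms with $e_v(\vartheta)=0$ for all $v\in V$, and
replace each $a_\vartheta$ by its leading coefficient. The multi-parameter
family used below is the one of \cite{BL}. We give a proof of its properties
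because we need them for the affine cone.

\begin{proposition}\label{deg}
The algebra $A_V$ is finitely generated, reduced, seminormal and of pure
dimension $n+1$. Let $w=\sum\lambda_iv_i$, with $\lambda_i\in\Q_{>0}$ and
$\sum\lambda_i=1$, regarded as a function on $\Theta$. Then:
\begin{enumerate}
\item[(a)] $Y_V=\Proj A_V$ is the central fiber of a polarized model $\cY_w$
satisfying Theorem \ref{main}(i).
\item[(b)] For each minimal prime $\fp\subset A_V$ there are $y\in S_\Q$ and
$\beta\in\Q$ such that $y\geq w+\beta l$ on $\Theta$, and $\fp$ is spanned
by the theta functions on which this inequality is strict.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The family.} Let $P=\cO[u_0,\dots,u_r]/((u_0\cdots u_r)^N-t)$. This is
a regular ring on which the $u_i$ are \'etale coordinates. Put
\[
\widetilde\theta=\theta\prod_iu_i^{-Nv_i(\theta)},\qquad
\cR=\bigoplus_{\theta\in\Theta}P\,\widetilde\theta\ \subset\ R\otimes_KP[1/t].
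\]
In the notation of (\ref{excess}),
\begin{equation}\label{product}
\widetilde\theta_1\cdots\widetilde\theta_p
=\sum_\vartheta a_\vartheta t^{-\val a_\vartheta}
\prod_iu_i^{Ne_{v_i}(\vartheta)}\;\widetilde\vartheta .
\end{equation}
So $\cR$ is a $P$-algebra, free as a module, and $A_V=\cR/(u_0,\dots,u_r)$.

For each $i$ we have $P[1/t]=K_N[u_j^{\pm1}:j\neq i]$. Extend $v_i$ to a
valuation on $R\otimes P[1/t]$ by taking the minimum over degrees and over
monomials in these $u_j$. By (\ref{vi}) its value on
$\sum f_\theta\widetilde\theta$ is $\frac1N\min_\theta\ord_{u_i}f_\theta$.
Hence $\cR$ is the subring on which all the $v_i$ are nonnegative. It is
therefore a normal domain, and $u_i\cR=\cR\cap\{v_i>0\}$ is prime.

\emph{Finite generation.} For $a\in\Z^r$, the coefficient of
$u_1^{-a_1}\cdots u_r^{-a_r}$ in the degree $l$ part of $\cR$ ranges over
\[
\{s\in R_l\otimes K_N:\ v_0(s)\geq0,\ Nv_i(s)\geq a_i\text{ for }1\leq i\leq r\}.
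\]
Take $\cX$ as in (M), and let $E_i$ be the component given by $v_i$. By
(\ref{lip}), the inequality $v_0(s)\geq0$ implies $x(s)\geq-C'l$ for all
$x\in S$. So the module above is $H^0(\cX,lD-\sum a_iE_i)$, where $D$ is a
fixed divisor extending $L$, with large coefficients along the components
not in $V$. Again by (\ref{lip}), every $\widetilde\theta$ has its
multidegree $(l,a)$ in the cone $|a_i|\leq NC'l$, and we may take $C'$ to be
an integer. Every nonzero divisor in this rational cone is ample on the
generic fiber, hence big over $\cO_N$. On a projective $\Q$-factorial klt
model with trivial canonical class, the ring of sections over a rational
polyhedral cone of relatively big divisors is finitely generated
\cite[Corollary 1.1.9]{BCHM}. This ring and $P$ generate $\cR$.

\emph{Singularities.} View a nonzero element $\zeta\in R_1$ as a rational
function on $\Spec\cR$, and consider the top degree form
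\[
\widehat\eta=\eta\wedge d\log u_1\wedge\cdots\wedge d\log u_r\wedge d\log\zeta .
\]
It does not change if $\zeta$ is multiplied by an element of $K_N(X)$. Hence
it has no zeros or poles where $t\neq0$, the vertex of the cone having
codimension $n+1\geq2$. The divisor $\{u_i=0\}$ is birationally
$E_i\times(\C^*)^{r+1}\subset\cX\times(\C^*)^{r+1}$, with torus coordinates
$u_j$ ($j\neq i$) and $t^{-v_i(\zeta)}\zeta$. So $\widehat\eta$ has a simple
pole there, and $\operatorname{div}\widehat\eta=-\sum_i\{u_i=0\}$. Any
divisorial valuation with a center on $\Spec\cR$ also has one on
$\cX\times(\mathbb P^1)^{r+1}$, where $-\operatorname{div}\widehat\eta$ is a
log canonical boundary. Therefore $(\Spec\cR,\sum_i\{u_i=0\})$ is log
canonical.

We now use \cite[Theorem 4.54]{Ko}: if a scheme is flat over a smooth base,
and is log canonical together with the preimage of a full set of coordinate
hyperplanes, then its fiber over the origin is semi-log canonical. So
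$\Spec A_V$ is reduced and seminormal. It has pure dimension $n+1$ by
flatness.

\emph{Proof of (a).} For $N'$ sufficiently divisible, $u_i\mapsto
t^{\lambda_i/N}$ defines a map $P\to\cO_{N'}$. Put
\[
\cR_w=\cR\otimes_P\cO_{N'}=\bigoplus_\theta\cO_{N'}\,t^{-w(\theta)}\theta,
\qquad \cY_w=\Proj\cR_w .
\]
This is a model of $X$ with reduced central fiber $Y_V$, so it is normal.
The computation above, without $\zeta$, shows that $\Omega\wedge
du_0\wedge\cdots\wedge du_r$ has no zeros or poles on $\Proj\cR$. The map
$\Proj\cR\to\Spec P$ is smooth at the generic points of $Y_V$, and so
$\Omega$ generates the relative canonical bundle at these points. This
remains true after base change. Thus $\operatorname{div}\eta=-Y_V$ on
$\cY_w$. It follows that $K_{\cY_w}\sim0$, that $(\cY_w,Y_V)$ is log
canonical, and that the components of $Y_V$ give points of $S_\Q$. Since
$\cY_w$ is smooth outside $Y_V$ it is klt, hence Cohen-Macaulay, and the
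assertions about $Y_V$ follow by adjunction.

\emph{Proof of (b).} The localization of $\cR_w$ at $\fp$ is a discrete
valuation ring. On $K_{N'}(X)$ its valuation is the point $y\in S_\Q$ given
by the corresponding component. On sections of degree $l$ it therefore
equals $y-\beta l$ for a rational constant $\beta$. It is nonnegative on
$t^{-w(\theta)}\theta$, and $\fp$ is the image of the ideal where it is
positive. By (\ref{vi}) at $y$, this image is spanned by theta functions.
\end{proof}

\subsection{Comparison of components}

We call a minimal prime $\fp$ of $A_V$ a \emph{component of $V$}, and write
$\Theta(\fp)$ for the set of theta functions not in $\fp$. By Proposition
\ref{deg} this set is a basis of the domain $A_V/\fp$, which has dimension
$n+1$. So for some $c_1>0$
\begin{equation}\label{thick}
\#\big(\Theta(\fp)\cap\Theta_l\big)\geq c_1l^n
\quad\text{for all large multiples $l$ of some integer.}
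\end{equation}
Since $A_V$ is reduced, the sets $\Theta(\fp)$ cover $\Theta$.

The algebra $A_V$ is graded by the degree and by the weight
\[
\wt(\theta)=(v(\theta))_{v\in V}\in\Q^V/\Q\cdot(1,\dots,1),
\]
so a torus acts on $Y_V$. The points $\wt(\theta)/l(\theta)$, for
$\theta\in\Theta(\fp)$ of positive degree, are the rational points of a
rational polytope $Q(\fp)$. Its dimension, which we denote by $\rk\fp$, is
the dimension of the general orbit on the component.

A formal rational combination $\xi=\sum\xi_x\,x$ of points of $S_\Q$ defines
a function on $\Theta$. Its \emph{mass} is $\sum\xi_x$. We say that $\xi$ is
\emph{trivial on $\fp$} if it has mass zero and agrees on $\Theta(\fp)$ with
a constant multiple of $l$. Thus $\rk\fp$ is the dimension of the space of
combinations of mass zero supported on $V$, modulo those trivial on $\fp$.

\begin{lemma}\label{refine}
If $V\subset V'$ and $\fp'$ is a component of $V'$, then
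$\Theta(\fp')\subset\Theta(\fp)$ for some component $\fp$ of $V$.
\end{lemma}

In this situation we say that $\fp'$ \emph{refines} $\fp$.

\begin{proof}
Otherwise choose, for each $\fp$, a theta function in
$\Theta(\fp')\setminus\Theta(\fp)$. Their product vanishes in the reduced
ring $A_V$, since it lies in every minimal prime. It does not vanish in
$A_{V'}$, since $\fp'$ is prime. But a term of the product which is kept in
$A_{V'}$ is also kept in $A_V$.
\end{proof}

\begin{lemma}\label{atoms}
Let $\fp'$ be a component of $V'$.
\begin{enumerate}
\item[(a)] If $x,x'\in S_\Q$ and $x-x'$ is trivial on $\fp'$, then $x=x'$.
\item[(b)] If $\fp'$ refines a component $\fp$ of $V\subset V'$, then
$\rk\fp\leq\rk\fp'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts follow from one observation. Let $A$ be a graded domain whose
basis is a subset of $\Theta$ containing $\Theta(\fp')$. Let $g$ be a
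function on this basis which vanishes on $\Theta(\fp')$, and suppose that
$g(\vartheta)\geq g(\theta)+g(\theta')$ whenever $\vartheta$ occurs in
$\theta\theta'$. We claim that $g\leq0$.

Suppose that $g(\theta_0)>0$, where $\theta_0$ has degree $l_0$. Let $p_l$
and $z_l$ count the basis elements of degree $l$ with $g>0$ and with $g=0$.
Multiplication by $\theta_0$ is injective and sends the span of
$\{g\geq0\}$ into the span of $\{g>0\}$. So $z_l\leq p_{l+l_0}-p_l$, and
\[
z_{l_0}+z_{2l_0}+\cdots+z_{bl_0}\leq p_{(b+1)l_0}=O(b^n).
\]
By (\ref{thick}) the left side grows like $b^{n+1}$. This proves the claim.

For (a), let $g=x-x'-\beta l$ vanish on $\Theta(\fp')$. The ring
$A_{\{x'\}}=\cR/u_0\cR$ is a domain. For a term $\vartheta$ of
$\theta\theta'$ in this ring,
\[
g(\vartheta)-g(\theta)-g(\theta')=e_x(\vartheta)-e_{x'}(\vartheta)
=e_x(\vartheta)\geq0 .
\]
So $g\leq0$ on $\Theta$. Exchanging $x$ and $x'$ gives $g=0$. By (\ref{vi}),
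$x-x'=\beta l$ on all sections. Every rational function is a ratio of two
sections of the same degree, so $x=x'$.

For (b), let $\xi$ be supported on $V$ and trivial on $\fp'$, say
$\xi=\beta l$ on $\Theta(\fp')$. Then $g=\xi-\beta l$ is a grading of
$A_V/\fp$. The claim applied to $g$ and $-g$ shows that $\xi$ is trivial on
$\fp$. The inequality of ranks follows.
\end{proof}

The next lemma says that a single component detects the denominator of a
point of the skeleton. It depends on $A_V$ being reduced.

\begin{lemma}\label{integral}
Let $\fp$ be a component of $V$, and let $x\in V$, $k\in\Z_{\geq0}$ and
$\beta\in\Q$. If $kx-\beta l$ takes integer values on $\Theta(\fp)$, then it
does so on all of $\Theta$. If moreover $k>0$, then $x\in S_k$.
\end{lemma}

\begin{proof}
Number $V$ so that $x=v_0$. The domain $\cR/u_0\cR$ is free over
$\C[u_1,\dots,u_r]$ with basis $\widetilde\theta$. Define a linear map over
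this polynomial ring by
\[
\gamma(\widetilde\theta)
=\exp\big(2\pi i\,(kx(\theta)-\beta l(\theta))\big)\,\widetilde\theta .
\]
A term of (\ref{product}) survives modulo $u_0$ only if $e_x(\vartheta)=0$.
In that case $x(\vartheta)-\sum_jx(\theta_j)=-\val a_\vartheta$, which is an
integer because $a_\vartheta\in K$. Hence $\gamma$ is a ring automorphism.

Localize $\cR/u_0\cR$ at the preimage of $\fp$, which $\gamma$ preserves. As
$A_V$ is reduced, the maximal ideal is generated by $u_1,\dots,u_r$. The map
$\gamma$ fixes these generators, and by hypothesis it fixes the residue
field. So it acts trivially on the associated graded ring. Each
$\widetilde\theta$ is an eigenvector with a nonzero initial form, and its
eigenvalue must be $1$. This is the first assertion.

By (\ref{vi}) we get $kx(s)\in\beta l+\Z$ for every nonzero $s\in R_l$.
Taking ratios, $kx$ is integral on $K(X)$.
\end{proof}

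\subsection{Counting rational points of the skeleton}

\begin{proposition}\label{rank}
There is an integer $k_0$ such that, for every finite set $V\subset S_\Q$
containing $S_{k_0}$, all components of $V$ have rank at least $m$.
\end{proposition}

\begin{proof}
Put $V_j=S_{j!}$, and call a component \emph{deficient} if its rank is less
than $m$. By Lemmas \ref{refine} and \ref{atoms}(b), a deficient component
of a set refines a deficient component of any nonempty subset. So it
suffices to find one $V_j$ without deficient components. Suppose there is
none. Each $V_j$ has finitely many components, so K\"onig's lemma gives
deficient components $\fp_j$ of $V_j$ with
\[
\Theta(\fp_1)\supset\Theta(\fp_2)\supset\cdots .
\]

Let $W$ be the space of formal rational combinations of points of $S_\Q$,
modulo those which are trivial on some $\fp_j$. Let $W_0$ and $W_1$ be its
parts of mass $0$ and mass $1$. Any $m$ combinations of mass zero are
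supported on some $V_j$, and a nontrivial linear combination of them is
trivial on $\fp_j$. Hence
\[
d=\dim_\Q W_0<m .
\]
Let $\sigma:S_\Q\to W_1$ be the tautological map. Its image spans $W_1$
affinely. Let $I\subset W$ be the subgroup given by the combinations $\xi$
such that $\xi-\beta l$ is integral on $\Theta(\fp_j)$ for some $j$ and some
$\beta\in\Q$. This condition depends only on the class of $\xi$ in $W$. The
map $\sigma$ has three properties.
\begin{enumerate}
\item \emph{It is injective.} This is Lemma \ref{atoms}(a).

\item \emph{Its image is closed under rational convex combinations.} Let
$w=\lambda x+(1-\lambda)x'$ with $x\neq x'$ and $\lambda\in(0,1)$ rational.
Choose $j$ with $x,x'\in V_j$. By Lemma \ref{refine}, $\fp_j$ refines a
component of $\{x,x'\}$. Proposition \ref{deg}(b) for this component gives a
point $y\in S_\Q$ such that $y-w$ is trivial on $\fp_j$. So
$\sigma(y)=\lambda\sigma(x)+(1-\lambda)\sigma(x')$.

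\item \emph{For $k\geq1$, we have $k\sigma(x)\in I$ if and only if $x\in
S_k$.} If $x\in S_k$, then $kx$ is integral on $\Theta$. The converse is
Lemma \ref{integral}, applied with $j$ so large that $x\in V_j$.
\end{enumerate}

Let $\Delta$ be the convex hull of $\sigma(S_\Q)$ in the real affine space
spanned by $W_1$. A rational point of $\Delta$ is a rational convex
combination of points of $\sigma(S_\Q)$. So by property 2, $\sigma(S_\Q)$ is
the set of all rational points of $\Delta$. Choose $x$ with $\sigma(x)$ in
the interior of $\Delta$, and $k_1$ with $x\in S_{k_1}$. Put $I_0=I\cap W_0$;
by property 3 it spans $W_0$. Also by property 3, every point of
$(\sigma(x)+I_0)\cap\Delta$ lies in $\sigma(S_{k_1})$. Therefore
\begin{equation}\label{finite}
(\sigma(x)+I_0)\cap\Delta\quad\text{is finite.}
\end{equation}

Since $\sigma(x)$ is an interior point, (\ref{finite}) shows that $I_0$ is
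discrete, so it is a lattice in $W_0\otimes\R$. It also shows that $\Delta$
is bounded. For otherwise $\Delta$ would contain a tube of fixed radius
around a ray starting at $\sigma(x)$. By Dirichlet's approximation theorem
such a tube contains infinitely many points of $\sigma(x)+I_0$.

Now $\sigma$ embeds $S_k$ in the intersection of the bounded set $\Delta$
with a translate of $\frac1kI_0$. Hence $\#S_k=O(k^d)$. Since $d<m$, this
contradicts (\ref{count}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $V$ as in Proposition \ref{rank}, any $w$, and $\cY=\cY_w$.
Propositions \ref{deg} and \ref{rank} give (i) and (ii). If $m=n$, each
component has a dense orbit, so it is toric. The conductor $D$ on its
normalization is a reduced invariant divisor, and is anticanonical because
the dualizing sheaf of $Y$ is trivial. The toric boundary minus $D$ is then
effective and linearly equivalent to zero on a projective variety. So it
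vanishes.
\end{proof}

\begin{remark}
A general point of $S$ arranges the theta functions as lattice points of a
convex body, the Okounkov body, which is the tool used in \cite{Li2}. The
set $\Delta$ is the same construction with the roles exchanged. The points
of $S_k$ are treated as theta functions of the mirror, and averaging
valuations takes the place of multiplying sections. The mirror itself is
not needed.
\end{remark}

\section{Correspondence of the Two Bases}

From now on $m=n$. We fix $V$ as in Proposition \ref{rank}, together with
$w$. We write $Y_i$, $\fp_i$ and $Q_i$ for the components of $Y=Y_V$, their
primes and their polytopes. For a theta function of positive degree put
\[
c(x,\theta)=\frac{v_0(\theta)-x(\theta)}{l(\theta)},\qquad x\in S .
\]
Let $B\subset C^0(S)$ be the closure of the set of these functions, and
write $c(x,q)$ for the value of $q\in B$ at $x$. The set $B$ does not depend
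on the choice of the bases $\Theta_l$ \cite{BL}. We first determine its
structure, and then relate it to the Ricci-flat metric.

\subsection{The dual polyhedron}

\begin{theorem}\label{poly}
The space $B$ is the union of embedded copies of the $n$-dimensional
rational polytopes $Q_i$, and has the following properties.
\begin{enumerate}
\item[(a)] For $x\in S_\Q$, the function $c(x,\cdot)$ is convex and
rationally piecewise affine on each $Q_i$.
\item[(b)] Two distinct cells $Q_i$ meet in a union of common proper faces.
Every facet lies in exactly two cells.
\item[(c)] For a face $F$, let $\Lambda_F$ be the lattice generated by the
pairs $(l(\theta),\wt\theta)$ with $c(\cdot,\theta)\in F$. Say that a point
$q$ in the relative interior of $F$ has \emph{level} $l$ if
$(l,lq)\in\Lambda_F$. Then for every $l\geq1$, the map $\theta\mapsto
c(\cdot,\theta)$ is a bijection from $\Theta_l$ to the points of $B$ of
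level $l$.
\end{enumerate}
\end{theorem}

\begin{proof}
The domain $A_V/\fp_i$ has dimension $n+1$, and its degrees and weights
generate a lattice of rank $n+1$. So the ratio of two elements of the same
degree and weight is algebraic over $\C$, hence constant. Therefore
$\theta\mapsto(l(\theta),\wt\theta)$ identifies $\Theta(\fp_i)$ with a
finitely generated semigroup $\Gamma_i$, which spans the cone over $Q_i$.

\emph{Step 1. For each $\theta$ of positive degree and each $b\geq1$, the
power $\theta^b$ in $A_V$ is a multiple of a single theta function
$\theta_b$, and $c(\cdot,\theta_b)=c(\cdot,\theta)$.}

The spectrum of $A_V[\theta^{-1}]$ is connected. Otherwise there is a
nontrivial idempotent $\epsilon$. All large powers of $\epsilon\theta$ lie
in $A_V$, so $\epsilon\theta\in A_V$ by seminormality. Expand it in theta
functions. The coefficient of $\theta$ can be read off modulo any $\fp_i$
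with $\theta\notin\fp_i$. It is $1$ if $\epsilon=1$ on that component and
$0$ if $\epsilon=0$ there, which is absurd.

If $\theta\notin\fp_i$, exactly one term $\vartheta_i$ of $\theta^b$ lies in
$\Theta(\fp_i)$, and every term arises in this way. If $Y_i$ and $Y_j$ meet
at a point where $\theta\neq0$, then $\theta^b\notin\fp_i+\fp_j$. So some
term lies in $\Theta(\fp_i)\cap\Theta(\fp_j)$, and $\vartheta_i=\vartheta_j$.
By connectedness there is only one term, $\theta_b$. For $x\in S_\Q$ the
ring $A_{V\cup\{x\}}$ is reduced, so this term is kept there as well. Thus
$e_x(\theta_b)=0$, which says that $c(x,\theta_b)=c(x,\theta)$. The points
of $S_\Q$ are dense in $S$, so Step 1 follows.

We note a consequence. If $\theta\in\Theta(\fp_i)\cap\Theta(\fp_j)$ with
$i\neq j$, the same holds for every $\theta_b$. So $\theta$ does not vanish
identically on $Y_i\cap Y_j$. This intersection lies in the toric boundary
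of $Y_i$, and hence $\wt(\theta)/l(\theta)$ lies on the boundary of $Q_i$.

\emph{Step 2. The cells.} By Step 1, for $\theta\in\Theta(\fp_i)$ the
function $c(\cdot,\theta)$ depends only on the rational point
$q=\wt(\theta)/l(\theta)$ of $Q_i$. Call it $\iota_i(q)$. Fix $x\in S_\Q$.
By (\ref{excess}) the function $v_0-x$ is subadditive on $\Gamma_i$, so
$\iota_i(q)(x)$ is convex in $q$.

Let $\fp'$ run over the components of $V\cup\{x\}$ which refine $\fp_i$.
Each $\Theta(\fp')$ is a finitely generated subsemigroup of $\Gamma_i$ on
which $v_0-x$ is additive. It determines a rational polytope in $Q_i$ on
whose rational points $\iota_i(q)(x)$ is affine. By Lemma \ref{refine} and
the consequence just noted, every element of $\Gamma_i$ over the interior of
$Q_i$ lies in one of these subsemigroups. So the finitely many polytopes
cover $Q_i$, and $\iota_i(q)(x)$ extends to a convex, rationally piecewise
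affine function on $Q_i$.

By (\ref{lip}) the functions $\iota_i(q)$ are uniformly Lipschitz on $S$.
Hence $\iota_i$ extends to a continuous map $Q_i\to B$. It is injective,
because the values of $\iota_i(q)$ on $V$ determine $q$. The images are
compact and contain all theta functions, so they cover $B$. This proves the
first assertion and (a).

\emph{Step 3. Intersections.} Let $y_i$ and $\beta_i$ be given by
Proposition \ref{deg}(b), and put
\[
h_i(q)=\sum_k\lambda_k\,c(v_k,q)-c(y_i,q)-\beta_i .
\]
This is a nonnegative continuous function on $B$. It vanishes at a theta
function exactly when that function is in $\Theta(\fp_i)$. On each $Q_j$ it
is concave and rationally piecewise affine, so its zero set there is a union
of faces. The rational points of these faces come from
$\Theta(\fp_i)\cap\Theta(\fp_j)$. Therefore $\iota_i(Q_i)=\{h_i=0\}$, and
$\iota_i(Q_i)\cap\iota_j(Q_j)$ is a union of faces of $Q_j$, on which
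$\iota_i=\iota_j$. By symmetry it is also a union of faces of $Q_i$. A
convex set contained in a union of faces lies in one of them, so the maximal
faces in the two descriptions agree. They are proper by Step 1.

We now identify $Q_i$ with its image. We have seen that
$c(\cdot,\theta)\in Q_i$ if and only if $\theta\in\Theta(\fp_i)$. In
particular a theta function is determined by its degree and its point in
$B$.

Let $F$ be a facet of $Q_i$. The ideal of the corresponding divisor
$Z\subset Y_i$ is spanned by the theta functions not in $F$. So the
components containing $Z$ correspond to the cells containing $F$. By Theorem
\ref{main}, $Y$ has exactly two branches along $Z$. Suppose both lie on
$Y_i$. Then the open orbit of $Z$ is the quotient of the orbit above it, in
the normalization, by a translation of order two. A generator of the
dualizing sheaf pulls back to a constant multiple of the invariant
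logarithmic form, whose residue is invariant under translation. But the
residues on the two branches of a node are opposite. This contradiction
completes (b).

\emph{Step 4. Lattice points.} Only surjectivity in (c) remains. Let $q$ be
a point of level $l$ in the relative interior of a face $F$ of $Q_i$, and
put $\alpha=(l,lq)$. The part of $\Gamma_i$ over $F$ is a finitely generated
semigroup with group $\Lambda_F$, and $\alpha$ is in the relative interior
of its cone. So $b\alpha\in\Gamma_i$ for all large $b$. Let $\vartheta_b$ be
the corresponding theta function.

All the $\vartheta_b$ are nonzero on the same components, namely those whose
cell contains $q$. Any term of $\vartheta_b\vartheta_{b'}$ in $A_V$ has
degree $(b+b')l$ and lies at $q$, so this product is a nonzero multiple of
$\vartheta_{b+b'}$. Let $f$ be the element of the total ring of fractions
which equals $\vartheta_{b+1}/\vartheta_b$ on these components and $0$ on
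the others. For large $b'$, the power $f^{b'}$ is a multiple of
$\vartheta_{b'}$. By seminormality $f\in A_V$. It is nonzero modulo $\fp_i$
and has degree and weight $\alpha$. So $\alpha\in\Gamma_i$.
\end{proof}

By Lemma \ref{integral} with $k=0$, the degrees occurring in $\Gamma_i$ have
no common factor. So $\Lambda_{Q_i}$ defines an integral affine structure on
$Q_i$, in which the interior points of level $l$ are those with coordinates
in $\frac1l\Z$. Counting them shows that $B$ has total affine volume
$(L^n)/n!$.

\subsection{Legendre transform}

We recall what is known about the metric. A \emph{semipositive potential} on
the Berkovich space of $X$ is a uniform limit of functions
$\max_j(\frac1l\log|s_j|+a_j)$, where the $s_j\in R_l$ have no common zero
and the $a_j$ are constants. On the skeleton, $\log|s|(x)=-x(s)$. By
(\ref{vi}) and the compactness of $B$, every such potential $\psi$
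satisfies, for $x\in S$,
\begin{equation}\label{ctransform}
\psi(x)=\max_{q\in B}\big(c(x,q)-\psi^*(q)\big),\qquad
\psi^*(q)=\max_{x\in S}\big(c(x,q)-\psi(x)\big).
\end{equation}

Li \cite{Li1} proves that the rescaled potentials of the Ricci-flat metrics
on the fibers $X_t$ converge to a semipositive potential $\phi$. By
\cite{Li2} and \cite{BL}, there is an open set $U_0$ of full measure in the
open $n$-simplices of $S$ with the following two properties. Over $U_0$ we
have $\phi=\phi\circ\rho$, where $\rho$ is the retraction onto the dual
complex. On $U_0$ the function $\phi$ is smooth and convex, and
$\det(\partial^2\phi/\partial x^i\partial x^j)$ is a constant whose integral
is $(L^n)/n!$. Here $x^1,\dots,x^n$ are $n$ of the barycentric coordinates.
This is the semi-flat setting of \cite{LYZ}.

\begin{theorem}\label{legendre}
For $x\in U_0$ the function $c(x,\cdot)-\phi^*$ has a unique maximum point
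$\tau(x)\in B$. On an open set $U\subset U_0$ of full measure, $\tau$ is a
diffeomorphism onto an open set of full measure in the interiors of the
cells of $B$. Under this map the functions
$\widetilde x_j=\partial\phi/\partial x^j$ become local integral affine
coordinates on the cells.
\end{theorem}

\begin{proof}
Call a point of an open $n$-simplex generic if $1,x^1,\dots,x^n$ are
linearly independent over $\Q$. Near such a point the function $-x(s)$ is
affine for each nonzero section $s$, with slope in $\Z^n$. The residue field
of a generic valuation is $\C$. So if two elements of $\Theta_l$ had the
same slope, a linear combination of them would violate (\ref{vi}). Passing
to a common degree, we see that distinct rational points of $B$ have
distinct slopes at every generic point.

Fix $x_0\in U_0$ and a small closed ball $U'\subset U_0$ about it. For $p$
near $D\phi(x_0)$, let $\ell_p$ be the affine function of slope $p$ tangent
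to $\phi$. By strict convexity we can choose $\delta>0$, a rational
$n$-simplex $\Sigma\subset U'$ with $x_0$ in its interior, and an open
neighborhood $\Pi$ of $D\phi(x_0)$, so that the following holds for
$p\in\Pi$. The point of tangency is interior to $\Sigma$, we have
$\ell_p+\delta>\phi$ on $\Sigma$, and $\ell_p+\delta<\phi$ on $\partial U'$.
Define
\[
\psi_p=\max(\phi,\ \ell_p\circ\rho+\delta)\ \text{ over }U',\qquad
\psi_p=\phi\ \text{ elsewhere.}
\]
This potential is semipositive. Indeed it is a uniform limit of the
piecewise linear potentials obtained by approximating $\phi$ and
$\ell_p+\delta$ with rational data. For piecewise linear potentials,
semipositivity is a local property and is preserved by taking maxima
\cite[\S3]{GM}.

Apply (\ref{ctransform}) to $\psi_p$ at $x_0$. It gives $q\in B$ with
$c(\cdot,q)-\psi_p^*(q)\leq\psi_p$, with equality at $x_0$. A convex function
which lies below an affine one and touches it at an interior point is equal
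to it. So $c(\cdot,q)$ is affine on $\Sigma$, with slope $p$.

Let $B'\subset B$ be the set of $q$ for which $c(\cdot,q)$ is affine on
$\Sigma$. This means that its value at the barycenter is the mean of its
values at the vertices. By Theorem \ref{poly}(a), $B'$ is a closed rational
subpolyhedron, and the slope $\mathrm{sl}:B'\to\R^n$ is rationally piecewise
affine. It is injective on rational points, hence injective, and its image
contains $\Pi$.

Now let $x\in\Sigma$ with $p=D\phi(x)\in\Pi$, and let $q$ maximize
$c(x,\cdot)-\phi^*$. The convex function $c(\cdot,q)-\phi^*(q)$ touches
$\phi$ from below at $x$, so it is differentiable there with gradient $p$.
Take rational points $q_k\to q$ and generic points $x_k\to x$. The slope of
$c(\cdot,q_k)$ at $x_k$ is rational and tends to $p$. For large $k$ it is
therefore also the slope of a rational point of $B'$, which must be $q_k$
itself. Hence $q\in B'$. This proves uniqueness, and shows that near $x_0$
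\[
\tau=\mathrm{sl}^{-1}\circ D\phi .
\]
Moreover $c(\cdot,q)-\phi^*(q)\leq\psi_p-\delta$, and on $S$ the right side
is less than $\phi$ except at $x$. So $x$ is determined by $q$, and $\tau$
is injective on $U_0$.

Outside finitely many hyperplanes, $\mathrm{sl}^{-1}$ is locally an affine
isomorphism onto an open subset of a cell. Let $U\subset U_0$ be the open
set over which this holds; it has full measure. By Theorem \ref{poly}(c),
$\mathrm{sl}$ sends points of level $l$ into $\frac1l\Z^n$. Conversely, at a
fixed generic point of $\Sigma$, the degrees and slopes of sections form a
semigroup which generates $\Z^{n+1}$, and $\Pi$ lies in the interior of its
Okounkov body. By \cite[Theorem 1.6]{KK}, for large $l$ every point of
$\frac1l\Z^n$ in a given compact subset of $\Pi$ comes from a section of
degree $l$. By (\ref{vi}) it then comes from an element of $\Theta_l$. So
for all large $l$ the map $\mathrm{sl}$ locally matches the points of level
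$l$ with $\frac1l\Z^n$, and it is an isomorphism of integral affine
structures.

Finally, the volume of $\tau(U)$ is $\int_U\det D^2\phi=(L^n)/n!$, which is
the volume of $B$.
\end{proof}

\begin{remark}
Over $U$, the transform of \cite{LYZ} matches the line bundle $L^l$ with the
Lagrangian section $\widetilde y_j=l\,\widetilde x_j$ (mod $\Z$) of the dual
torus fibration. This section meets the zero section where
$l\,\widetilde x\in\Z^n$. Mirror symmetry predicts that the intersection
points give a basis of $H^0(X,L^l)$. By Theorem \ref{legendre} they are the
points of level $l$ in $\tau(U)$. By Theorem \ref{poly}(c) a full basis is
obtained, for every $l$, by adding the remaining points of level $l$ of the
compact polyhedron $B$.
\end{remark}

\section{$B$ is the Base of a Torus Fibration}

We end by showing that $B$ is also the base of a fibration of the whole
Calabi-Yau manifold. Once Theorems \ref{main} and \ref{poly} are available,
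this follows from the gradient flow method of Ruan \cite{Ru}, in the form
given by Harada and Kaveh \cite{HK}. The tori are Lagrangian; we do not
claim that they are special.

\begin{theorem}\label{fibration}
Let $m=n$, let $t\neq0$ be small, and let $\omega$ be any K\"ahler form on
$X_t$ in the class $c_1(L)$. There is a continuous surjection $X_t\to B$
which, over the interior $Q_i^\circ$ of each cell, is symplectomorphic to
the standard projection $Q_i^\circ\times T^n\to Q_i^\circ$. These finitely
many open sets have full measure in $X_t$.
\end{theorem}

\begin{proof}
Let $s=t^{1/N'}$ be the parameter of $\cY$. For sufficiently divisible $l$,
the sections $t^{-w(\theta)}\theta$ with $\theta\in\Theta_l$ embed $\cY$ in
the product of a projective space and a disk. By Moser's theorem we may take
$\omega$ to be $1/l$ times the Fubini-Study form.

The torus acts diagonally on $Y$, with moment map
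$\sum|\theta|^2\wt(\theta)/(l\sum|\theta|^2)$. This maps $Y_i$ onto $Q_i$,
and identifies the open orbit with $Q_i^\circ\times T^n$. Suppose a point of
$Y_i\cap Y_j$ lies in the orbit of a face $F\subset Q_i$. The theta
functions in $F$ do not vanish at it, so $F\subset Q_j$ in $B$. Hence the
moment maps glue to a continuous surjection $Y\to B$.

After rotating the disk we may assume that $X_t$ is the fiber over a real
point $s_0>0$. Where the family is smooth, the flow of
$-\nabla\mathrm{Re}\,s/|\nabla\mathrm{Re}\,s|^2$ for the product metric
carries fibers to fibers and preserves their symplectic forms. Take a
resolution of $\cY$ which is an isomorphism for $s\neq0$ and on which $s$ is
locally a monomial. For a smooth metric on it we have $|ds|\geq
c_2|s|^a$, with $c_2>0$ and $a<1$. The product metric pulls back to at most
a constant multiple of the smooth one, so it satisfies the same kind of
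bound.

The speed of the flow is therefore $O(s^{-a})$, which is integrable. So the
flow converges uniformly to a continuous map $X_t\to Y$. The family is
smooth along the open orbits of $Y$, and over them this map is a
symplectomorphism, inverted by the backward flow. Its image is compact and
dense, hence all of $Y$. The open orbits have total volume $(L^n)/n!$, the
volume of $X_t$. Composing with $Y\to B$ gives the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} V. Alexeev and I. Nakamura, \emph{On Mumford's construction of
degenerating abelian varieties}, Tohoku Math. J. 51 (1999).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem{BL} H. Blum and Y. Liu, \emph{Valuative independence for
Calabi-Yau varieties}, arXiv:2604.27890.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Singular
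semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25
(2016).

\bibitem{G} M. Gross, \emph{Toric degenerations and Batyrev-Borisov
duality}, Math. Ann. 333 (2005).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich,
\emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GS1} M. Gross and B. Siebert, \emph{Mirror symmetry via logarithmic
degeneration data I}, J. Differential Geom. 72 (2006).

\bibitem{GS2} M. Gross and B. Siebert, \emph{From real affine geometry to
complex geometry}, Ann. of Math. 174 (2011).

\bibitem{GM} W. Gubler and F. Martin, \emph{On Zhang's semipositive
metrics}, Doc. Math. 24 (2019).

\bibitem{HK} M. Harada and K. Kaveh, \emph{Integrable systems, toric
degenerations and Okounkov bodies}, Invent. Math. 202 (2015).

\bibitem{Ka} A.-S. Kaloghiros, \emph{Some examples of Calabi-Yau pairs with
maximal intersection and no toric model}, in Birational Geometry and Moduli
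Spaces, Springer, 2020.

\bibitem{KK} K. Kaveh and A. Khovanskii, \emph{Newton-Okounkov bodies,
semigroups of integral points, graded algebras and intersection theory},
Ann. of Math. 176 (2012).

\bibitem{Ko} J. Koll\'ar, \emph{Families of Varieties of General Type},
Cambridge University Press, 2023.

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and
non-Archimedean analytic spaces}, in The Unity of Mathematics, Birkh\"auser,
2006.

\bibitem{LYZ} N. C. Leung, S.-T. Yau and E. Zaslow, \emph{From special
Lagrangian to Hermitian-Yang-Mills via Fourier-Mukai transform}, Adv. Theor.
Math. Phys. 4 (2000).

\bibitem{Li1} Y. Li, \emph{Degeneration of Calabi-Yau metrics and canonical
basis}, arXiv:2505.11087.

\bibitem{Li2} Y. Li, \emph{Valuative independence and metric SYZ
conjecture}, arXiv:2605.00516.

\bibitem{Mu} D. Mumford, \emph{An analytic construction of degenerating
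abelian varieties over complete rings}, Compositio Math. 24 (1972).

\bibitem{NX} J. Nicaise and C. Xu, \emph{The essential skeleton of a
degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).

\bibitem{Ru} W.-D. Ruan, \emph{Lagrangian torus fibration of quintic
hypersurfaces I: Fermat quintic case}, in Winter School on Mirror Symmetry,
Vector Bundles and Lagrangian Submanifolds, AMS/IP, 2001.

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry
is T-duality}, Nuclear Phys. B 479 (1996).

\end{thebibliography}

\end{document}
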